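\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumitem}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\EE{\mathcal{E}}
\newcommand\GG{\mathcal{G}}
\newcommand\HH{\mathcal{H}}
\newcommand\ve{\varepsilon}
\newcommand\vd{\delta}
\newcommand\vs{\sigma}
\newcommand\trel{t_{\mathrm{rel}}}
\newcommand\mk{\mathfrak{m}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cw}{cw}

\title{Mixing time and phase coexistence for the Ising model on uniform quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
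\maketitle

\begin{abstract}
We find the sharp exponential order of the mixing time of the low-temperature Ising model on a uniform quadrangulation with $n$ faces. Its logarithm, divided by $n^{1/4}$, converges to a constant times the min-max width of the Brownian sphere. We also prove an analog of the Wulff construction: the large deviations of the magnetization are given by the isoperimetric profile of the Brownian sphere. Both results rest on the existence of a deterministic surface tension, which we obtain by subadditivity along the labels of the Cori--Vauquelin--Schaeffer tree.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Mixing time of the Ising model on uniform quadrangulations.}

Let $Q_n$ be drawn uniformly among the rooted planar maps with $n$ faces, each of degree $4$ (multiple edges may occur). Write $V$ for its set of $n+2$ vertices, $d$ for its graph distance, and $\ell=(8n/9)^{1/4}$. The space $(V,d/\ell)$ with its uniform measure converges in law, in the Gromov--Hausdorff--Prokhorov sense, to the Brownian sphere $(S,D,\vol)$, see \cite{LG13,Mie13} and \cite[Theorem 7]{LG19}. The limit is a geodesic space homeomorphic to the $2$-sphere \cite{LGP}. We work on a probability space where the convergence is almost sure.

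Given $Q_n$, the Ising measure at inverse temperature $\beta$ is
\[
\mu(\vs)\propto\exp\Big(\beta\sum_{uv\text{ edge}}\vs_u\vs_v\Big),\qquad \vs\in\{-1,1\}^V .
\]
In the Glauber dynamics, each spin is resampled at rate $1$ from its conditional law given the others. We denote the inverse of its spectral gap by $\trel$. For any precision in $(0,1/2)$, the total variation and the uniform mixing times lie between $c\,\trel$ and $Cn\,\trel$ \cite{LP}. Our first theorem therefore applies to all three.

To describe the limit, consider a finite graph $\Gamma$ embedded in $S$, whose edges are arcs of finite length. A \emph{region} $A$ is a union of faces of such a graph. Its boundary $\partial A$ is the set of edges that have $A$ on exactly one side, and $\Per(A)$ is their total length. An \emph{$\ve$-sweepout} is a sequence $A_0,\dots,A_k$ of regions of one graph, starting with no face and ending with all faces, such that each symmetric difference $A_{i-1}\oplus A_i$ has diameter at most $\ve$. The \emph{width} of $S$ is
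\[
W=\lim_{\ve\downarrow0}\ \inf_{\ve\text{-sweepouts}}\ \max_i\Per(A_i).
\]
This definition is modeled on the Almgren--Pitts width of a Riemannian surface \cite{Pitts}.

\begin{theorem}\label{Th_mix}
Let $\beta>\frac12\ln3$. There is a constant $\tau=\tau(\beta)\in[2\beta-\ln3,12\beta]$ such that
\[
\frac{\ln\trel}{\ell}\xrightarrow[n\to\infty]{}\tau W\qquad\text{in probability.}
\]
Moreover $0<W<\infty$ almost surely.
\end{theorem}

Our starting point is the work of Leh\'ericy \cite{Leh}, who bounded from below the size of the bottlenecks of $Q_n$ and deduced a bound on the mixing time of the random walk. There the passage from bottlenecks to mixing goes through Cheeger's inequality, and is not expected to be sharp. We do not return to the random walk. Theorem \ref{Th_mix} shows that for the Ising model, the cuts of the map determine the logarithm of the mixing time to first order, including its random limit.

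In a square box of $\Z^2$ with free boundary, the exponential slowdown was proved by Thomas \cite{Tho}. Its rate was identified with the surface tension by Martinelli \cite{Mar} at low temperature, and then in \cite{CGMS} up to the critical point. On general graphs, $\ln\trel$ is bounded in terms of the cutwidth \cite{BKMP}. Most rigorous work on the Ising model on random maps concerns the annealed model, in which the map is weighted by its partition function and exact enumeration is available \cite{AMS,CT}. Our model is quenched and has no known exact solution. A phase transition was established for the quenched model on causal triangulations in \cite{KY}. We do not know of earlier results on its dynamics or its interfaces on uniform maps.

\paragraph{Phase coexistence and bottlenecks.}

Our second theorem concerns the magnetization $M(\vs)=\frac1{n+2}\sum_v\vs_v$. For $0<u<1/2$, the length of the narrowest bottleneck of $S$ with volume at least $u$ on both sides is
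\[
J(u)=\inf\{\Per(A): A\text{ a region},\ u\le\vol(A)\le1-u\}.
\]

\begin{theorem}\label{Th_wulff}
Let $\beta>\frac12\ln3$. There is a constant $m_*=m_*(\beta)>0$ such that $|M|\to m_*$ in probability. Let $0<m<m_*$ and $u=\frac12(1-m/m_*)$. For every $\vd>0$, with probability tending to $1$,
\[
\tau J(u-)-\vd\ \le\ -\frac1\ell\ln\mu(|M|\le m)\ \le\ \tau J(u+)+\vd .
\]
Moreover $0<J(u)\le W$ almost surely.
\end{theorem}

Since $J$ is nondecreasing, this gives convergence to $\tau J(u)$ for all $m$ outside a deterministic countable set. The theorem is the analog on a random surface of the Wulff construction, for which see \cite{DKS,PV} on $\Z^2$ and \cite{Wou} for random couplings. The cost of an interface is of order $n^{1/4}$ rather than $n^{1/2}$, and the variational problem remains random in the limit. Separating cycles in the infinite-volume limits are studied in \cite{LGL,Rie}.

One difficulty is that short cycles of $Q_n$ can enclose a very large volume, so that many small droplets might be cheaper than one large droplet. We rule this out with the estimates of \cite{Leh} on the volume of hulls.

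\paragraph{Surface tension.}

Set $q=e^{-2\beta}$, so that our assumption reads $3q<1$. We identify the edges of $Q_n$ with those of its $4$-regular dual $Q_n^\dagger$. For a subgraph $G$ of $Q_n^\dagger$, let $Z(G)$ be the sum of $q^{|\eta|}$ over the \emph{even} sets $\eta$ of edges of $G$, those with even degree at every vertex. Let $Z_{xy}(G)$ be the same sum over the sets whose vertices of odd degree are $\{x\}\oplus\{y\}$. Put $g_G(x,y)=Z_{xy}(G)/Z(G)$ and $g=g_{Q_n^\dagger}$. Then $-\ln g(x,y)$ is the free energy of an interface running from the face $x$ to the face $y$. We extend $d$ to faces by choosing a vertex on each face.

\begin{theorem}\label{Th_tension}
Let $\beta>\frac12\ln3$. With the same constant $\tau$,
\[
\frac1\ell\,\max_{x,y}\big|-\ln g(x,y)-\tau\,d(x,y)\big|\xrightarrow[n\to\infty]{}0\qquad\text{in probability.}
\]
\end{theorem}

The strategy is subadditivity in a half-plane followed by absolute continuity. It is the one devised by Curien and Le Gall \cite{CLG} for first-passage percolation, and extended to quadrangulations in \cite{LehFPP}. Those papers use the skeleton decomposition. We cut the labeled tree along first passages of the labels instead, which gives a short argument. Correlation inequalities make up for the fact that $-\ln g$ is not a sum along a path.

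The condition $3q<1$ is the one under which the Peierls argument works on every quadrangulation. We expect the theorems to hold in the whole ordered phase, but we do not prove this.

\paragraph{Plan of the paper.}

Section \ref{Sec_mix} derives Theorem \ref{Th_mix} from some estimates on $Q_n$ (Proposition \ref{Prop_geo}) and two bounds on the cost of interfaces (Propositions \ref{Prop_barrier} and \ref{Prop_sweep}). Section \ref{Sec_geo} proves the estimates on $Q_n$, and Section \ref{Sec_tension} proves Theorem \ref{Th_tension}. The bounds on interfaces follow in Section \ref{Sec_inter}. Theorem \ref{Th_wulff} is proved in Section \ref{Sec_wulff}.

\section{Proof of the mixing time theorem}\label{Sec_mix}

\subsection{Preliminaries}

We use freely the Markov property and the monotonicity properties of the Ising model and of its dynamics \cite{FV,LP}. Let $B(v,R)$ be the set of vertices within distance $R$ of $v$. Let $\mu_B^+$ be the Ising measure in $B$ with plus spins outside, and $m_R(v)=\mu^+_{B(v,R)}(\vs_v)$. This is nonnegative and nonincreasing in $R$.

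The \emph{cutwidth} $\cw(B)$ is the minimum, over the orderings of $B$, of the largest number of edges joining an initial segment of $B$ to the rest of $B$. As in \cite{Leh}, the \emph{$r$-hull} of $v$ consists of the faces incident to $B(v,r-1)$, together with all components of their complement except the largest. Let $h(v,r)$ be its number of faces if this is at most $n/2$, and $0$ otherwise. Fix $\kappa>0$ such that $\theta=3qe^\kappa<1$.

\begin{proposition}\label{Prop_geo}
There is a tight sequence $H_n$ such that, with probability tending to $1$:
\begin{enumerate}[label=(\roman*)]
\item the maximal degree $\Delta$ is at most $\ln^2n$, and for all $\ve>0$ every $B\subset V$ of diameter at most $\ve\ell$ has $\cw(B)\le H_n\sqrt\ve\,\ell+\ln^4n$;
\item $\sum_{r\ge1}\theta^r\sum_v\deg(v)\,h(v,4r)^{5/4}\le H_nn$;
\item for every power of two $r\in[4,\ell]$, each vertex is within distance $r$ of a vertex $z$ with $h(z,5r)\le H_nn(r/\ell)^{1.1}$.
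\end{enumerate}
Furthermore, for each $R$ there is a constant $m_R$ such that
\begin{enumerate}[label=(\roman*),start=4]
\item $\frac1n\sum_v\varphi(v)(m_R(v)-m_R)\to0$ in probability, uniformly over the functions $\varphi:V\to[-1,1]$ that are $1$-Lipschitz for $d/\ell$.
\end{enumerate}
\end{proposition}

From any subsequence we can extract one along which Theorem \ref{Th_tension} and Proposition \ref{Prop_geo} hold almost surely. As $H_n$ is tight, it is then enough to prove Theorems \ref{Th_mix} and \ref{Th_wulff} along the indices where $H_n$ is below a fixed constant. (This also exhibits $W$ and $J(u\pm)$ as limits of random variables.) \emph{Outside Sections \ref{Sec_geo} and \ref{Sec_tension}, we therefore treat $(Q_n)$ and $S$ as deterministic, with these properties and with $H_n$ bounded.} Constants may depend on this sequence. The symbol $\omega(\ve)$ stands for a quantity that tends to $0$ with $\ve$, and statements involving such parameters are meant for $n$ large enough.

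Almost surely, two points sampled independently from $\vol$ are joined by a unique geodesic \cite{Mie09}. So $S$ has a countable dense set in which all pairs have this property. We choose maps $\pi$ from the vertices and faces of $Q_n$ to this set such that $D(\pi x,\pi y)=d(x,y)/\ell+o(1)$ uniformly, the image is $o(1)$-dense, and the uniform measure on $V$ is sent to a measure converging to $\vol$.

The following fact uses only the Gromov--Hausdorff convergence.
\begin{equation}\label{Eq_conn}
\parbox{0.85\textwidth}{For each $\rho>0$ there is $\ve>0$ such that, for every $v$, any two vertices outside $B(v,\rho\ell)$ are joined by a path avoiding $B(v,\ve\ell)$.}
\end{equation}
Indeed its analog holds on the round sphere, hence on $S$ by uniform continuity, and a path of $S$ can be followed in $Q_n$ up to an error $o(1)$.

By planar duality, an even set $z$ is the set $\partial U$ of edges between some $U\subset V$ and $V\setminus U$. These two sets are its \emph{sides}. If $z$ has diameter at most $\ve\ell$ with $\ve$ small, \eqref{Eq_conn} shows that exactly one side has diameter at most $\omega(\ve)\ell$. We denote it by $I(z)$.

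Let $U_\vs=\{v:\vs_v=-1\}$. Under $\mu$, the even set $\eta=\partial U_\vs$ has law proportional to $q^{|\eta|}$. Split each vertex of $Q_n^\dagger$ into two vertices of degree $3$, joined by an auxiliary edge of weight $1$. Then $\eta$ extends uniquely to an even set of the new graph, which is a union of vertex-disjoint cycles. We call them the \emph{loops} of $\vs$. The length $|c|$ of a loop does not count auxiliary edges. At most $C3^k$ loops of length $k$ visit a given face, and given disjoint loops are all present with probability at most $\prod q^{|c|}$. Hence, for numbers $a_c\ge0$,
\begin{equation}\label{Eq_peierls}
\mu\Big(\prod_{c\text{ loop of }\vs}(1+a_c)\Big)\le\exp\Big(\sum_ca_cq^{|c|}\Big).
\end{equation}
Given a threshold $r\ge\ln^2n$, call a loop \emph{long} if $|c|>r$ and \emph{short} otherwise. Let $\Lambda$ be the total length of the long loops. By \eqref{Eq_peierls},
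\begin{equation}\label{Eq_long}
\mu(e^{\kappa\Lambda})\le\exp\Big(Cn\sum_{k>r}\theta^k\Big)\le2 .
\end{equation}

Fix a small $\ve_0>0$. For $r\le\ve_0\ell$, let $\Omega_r^+$ be the set of $\vs$ such that $\Lambda=0$ and $U_\vs=\bigoplus_cI(c)$, the sum being over the loops of $\vs$. The event $\{\Lambda=0\}$ is the disjoint union of $\Omega_r^+$ and $\Omega_r^-=-\Omega_r^+$. Flipping a spin only changes loops that pass next to it, and the corresponding sets $I(c)$ cannot cover $V$. So no single flip leads from $\Omega_r^+$ to $\Omega_r^-$. Testing the spectral gap on the indicator of $\Omega^+_{\ve_0\ell}$ gives
\begin{equation}\label{Eq_slow}
\trel\ge e^{\kappa\ve_0\ell}/(Cn).
\end{equation}

We write $\Omega^\pm$ for $\Omega^\pm_{\ln^2n}$, and $\mu^+=\mu(\cdot\mid\Omega^+)$. We call \emph{negligible} a quantity that is $O(n^{-a})$ for every $a$, such as $1-\mu(\Omega^+\cup\Omega^-)$. On $\Omega^\pm$, for every vertex $u$ we have $\vs_u\prod_{c:u\in I(c)}(-1)=\pm1$. Therefore:
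\begin{equation}\label{Eq_local}
\parbox{0.85\textwidth}{For every $u$, the event $\Omega^+$ coincides, up to negligible probability, with an event depending on the spins within distance $o(\ell)$ of $u$.}
\end{equation}

\subsection{From interfaces to the spectral gap}

The next two propositions say that the free energy barrier between the two phases is $\tau W\ell$.

\begin{proposition}\label{Prop_barrier}
For every $0<w<W$ there is a set $\GG$ of configurations, with $\mu(\GG^c)\le e^{-(\tau w-o(1))\ell}$, such that no path of single flips within $\GG$ joins $\Omega^+$ to $\Omega^-$.
\end{proposition}

\begin{proposition}\label{Prop_sweep}
Assume $W<\infty$ and let $\ve>0$. There are an integer $k$ independent of $n$, deterministic sets $B_1,\dots,B_k\subset V$ of diameter at most $\ve\ell$, random configurations $\vs^0,\dots,\vs^k$, and an event $\HH$ of probability $1-o(1)$, such that:
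\begin{enumerate}[label=(\roman*)]
\item the law of $\vs^0$ is within $o(1)$ of $\mu^+$ in total variation;
\item on $\HH$, we have $\vs^k=-\vs^0$, and $\vs^i=\vs^{i-1}$ outside $B_i$ for each $i$;
\item $\P(\vs^i=\vs,\HH)\le e^{(\tau W+\ve)\ell}\mu(\vs)$ for all $i$ and $\vs$.
\end{enumerate}
\end{proposition}

We also need that small sets relax quickly. The argument is that of \cite{Mar,BKMP}.

\begin{lemma}\label{Lem_block}
If $B$ has diameter at most $\ve\ell$, the dynamics in $B$ with any fixed spins outside has relaxation time at most $e^{C\sqrt\ve\,\ell}$.
\end{lemma}

\begin{proof}
Join $\vs$ to $\vs'$ by updating the spins in an order that achieves $\cw(B)$. Suppose this path uses a given transition out of $\zeta$. Let $\bar\zeta$ agree with $\vs$ on the vertices already treated and with $\vs'$ on the others. Then $\bar\zeta$ determines $(\vs,\vs')$, and $\mu(\vs)\mu(\vs')\le e^{4\beta\cw(B)}\mu(\zeta)\mu(\bar\zeta)$. All rates are at least $\frac12e^{-2\beta\Delta}$. The canonical path bound \cite{LP} gives a relaxation time at most $2|B|e^{4\beta\cw(B)+2\beta\Delta}$, and we apply Proposition \ref{Prop_geo}(i).
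\end{proof}

\begin{lemma}\label{Lem_eigen}
The eigenvalue $\lambda=1/\trel$ has an eigenfunction $f$ such that $|f|\le1$, $f(-\vs)=-f(\vs)$ and $\mu^+(f)\to1$.
\end{lemma}

\begin{proof}
Increasing functions span all functions, so one of them, $F$, has a nonzero projection on the eigenspace. This projection is $\lim_{s\to\infty}e^{\lambda s}P_s(F-\mu(F))$, where $P_s$ is the semigroup, so it is increasing. Its odd part is an increasing nonzero eigenfunction $f$. We normalize it to be $1$ at the all-plus configuration. Then $|f|\le1$.

Let $s=e^{\kappa\ve_0\ell/2}$. By \eqref{Eq_long}, up to negligible probability, the stationary dynamics stays in one of the sets $\Omega^\pm_{\ve_0\ell}$ until time $s$. So the dynamics started from $\mu^+$ has law $\mu^+$ at time $s$, up to a negligible error.

Now start from all plus. Fix $v$ and let $B=B(v,\ve\ell)$. If $\ve$ is small, Lemma \ref{Lem_block} shows that the dynamics in $B$ with plus spins outside mixes long before time $s$. By monotonicity, the mean of $\vs_v$ at time $s$ is at most $\mu_B^+(\vs_v)$, up to a negligible error.

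We claim that $\mu_B^+(\vs_v)\le\mu^+(\vs_v)$, again up to a negligible error. Under $\mu$, reveal the spins of $V\setminus B$, the minus clusters that meet $V\setminus B$, and the neighbors of these clusters. On the remaining set $B'\subset B$ the conditional law is $\mu_{B'}^+$, and $\mu_{B'}^+(\vs_v)\ge\mu_B^+(\vs_v)$ if $v\in B'$. On $\Omega^+$, each minus vertex lies in some $I(c)$, and so does its cluster, which cannot cross $c$. So minus clusters have diameter $o(\ell)$, and $v\in B'$. By \eqref{Eq_local} with $u$ far from $B$, we may replace $\Omega^+$ by an event that depends on the revealed spins. The claim follows.

In the monotone coupling of the dynamics started from all plus and from $\mu^+$, the expected number of disagreements at time $s$ is thus negligible. Hence $e^{-\lambda s}=\mu^+(f)+o(1)$. Finally $\lambda s\to0$ by \eqref{Eq_slow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_mix}]
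Let $\EE$ be the Dirichlet form. Take $w$ and $\GG$ as in Proposition \ref{Prop_barrier}. Let $X$ be the set of configurations joined to $\Omega^+$ within $\GG$. Then $\mu(X)\to1/2$, and every flip leaving $X$ ends in $\GG^c$. By reversibility $\EE(\mathbf 1_X)\le(n+2)\mu(\GG^c)$. This proves $\liminf\ell^{-1}\ln\trel\ge\tau W$. Lemma \ref{Lem_block} with $B=V$ then shows that $W<\infty$.

For the upper bound, take $f$ from Lemma \ref{Lem_eigen} and apply Proposition \ref{Prop_sweep}. Let $f_i$ be the conditional mean of $f$ given the spins outside $B_i$. By Lemma \ref{Lem_block},
\[
\mu\big((f-f_i)^2\big)\le e^{C\sqrt\ve\,\ell}\EE(f)\le e^{C\sqrt\ve\,\ell}\lambda .
\]
On $\HH$ we have $f_i(\vs^{i-1})=f_i(\vs^i)$. By the Cauchy--Schwarz inequality,
\[
2-o(1)=\E\big[f(\vs^0)-f(\vs^k);\HH\big]\le2k\Big(\lambda\,e^{(\tau W+\ve+C\sqrt\ve)\ell}\Big)^{1/2}.
\]
Thus $\limsup\ell^{-1}\ln\trel\le\tau W$. Together with \eqref{Eq_slow}, this gives $W>0$.
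\end{proof}

\section{Cutwidth and hulls in finite quadrangulations}\label{Sec_geo}

We prove Proposition \ref{Prop_geo}, using the Cori--Vauquelin--Schaeffer bijection \cite{LGM}. It encodes $Q_n$, with a uniform distinguished vertex $v_*$, by a sign and a uniform labeled plane tree with $n$ edges. The vertices of the tree are those of $V\setminus\{v_*\}$. The root has label $0$, and labels change by $-1$, $0$ or $1$ along edges.

Index the corners in contour order, with period $2n$. Let $v_i$ and $L_i$ be the vertex and the label of corner $i$. Each corner sends one edge of $Q_n$ to its \emph{successor}, which is the next corner with label $L_i-1$, or $v_*$ if there is none. Labels are distances to $v_*$ up to a shift, and
\begin{equation}\label{Eq_dist}
d(v_i,v_j)\le L_i+L_j-2\min_{[i,j]}L+2 .
\end{equation}
The law of the tree is invariant under re-rooting at a given corner and under reflection. Let $\alpha=1/4.1$. By the moment bounds $\E|L_i-L_j|^{4p}\le C_p|i-j|^p$ of \cite[Lemma 4.4]{LGM} and Kolmogorov's criterion, there is a tight sequence $H_n'$ such that
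\begin{equation}\label{Eq_holder}
|L_i-L_j|\le H_n'\,\ell\,(|i-j|/n)^\alpha\quad\text{for all }i,j.
\end{equation}

A \emph{free tree} is a Galton--Watson tree with offspring law $(2^{-k-1})_{k\ge0}$ and independent uniform label increments. Our tree is a free tree conditioned to have $n$ edges, an event of probability at least $cn^{-3/2}$.

The dual map is easy to read on the tree. Each face contains exactly one edge of the tree, with which we identify it. Let $f_i$ be the edge followed by the contour from corner $i$ to corner $i+1$, and let
\[
p(j)=\max\{i<j:L_i\le L_j\}.
\]
If we cut the sphere along the tree, the edges of $Q_n$ divide the resulting polygon into one cell for each step $i$ of the contour. This cell is bounded by the step, by the edge sent from $i$, and by the edges sent from the zero, one or two corners $j$ with $p(j)=i$. Therefore:
\begin{equation}\label{Eq_dual}
\text{In $Q_n^\dagger$, the edge sent from corner $j$ joins $f_j$ to $f_{p(j)}$.}
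\end{equation}
The sequence $j,p(j),p(p(j)),\dots$ lists the weak running minima of the labels read backwards from $j$. It defines a path of $Q_n^\dagger$, which we call the \emph{descent} from $j$.

\begin{lemma}\label{Lem_descent}
With probability tending to $1$, for all $j$ and all $k\ge0$, at most $C(k+\ln n)$ indices of the descent from $j$ lie in $(j-2n,j]$ and have label at least $L_j-k$.
\end{lemma}

\begin{proof}
By re-rooting and reflection, we may count the weak running minima of $L$ read forwards from $0$. In a free tree, given the past of the contour, the next step visits a new child with a smaller label with probability $1/6$. The count is thus dominated by a sum of $k+1$ independent geometric variables of mean $6$. We conclude by Chernoff's bound, a union bound, and conditioning on the size.
\end{proof}

For $i<j$, the descents from $i$ and $j$ meet at a corner with label $\min_{[i,j]}L$. So the dual distance $d^\dagger$ satisfies
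\begin{equation}\label{Eq_dualdist}
d^\dagger(f_i,f_j)\le C\Big(L_i+L_j-2\min_{[i,j]}L+\ln n\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{Prop_geo}]
(i) The maximal degree is $O(\ln n)$ by \cite{GW} and Tutte's bijection, as in \cite[Section 2]{Leh}. We order $V$ by putting $v_*$ first and ordering the tree recursively. For a connected piece $P$ of the tree, list first a centroid $w$ of $P$, and then the components of $P\setminus\{w\}$ in their planar order around $w$.

A piece at depth $i$ has at most $(n+1)2^{-i}$ vertices. Its corners form at most $i+1$ intervals of the contour, each ending at the vertex where the next begins. By \eqref{Eq_holder}, its labels have range at most $\rho_i=C(i+1)2^{-\alpha i}H_n'\ell$.

A cut in the ordering lies in nested pieces $P_0\supset P_1\supset\cdots$, of which there are $O(\ln n)$. Consider an edge with both ends in $B\setminus\{v_*\}$ that crosses the cut, and let $P_i$ be the last piece containing both ends. Either the edge is incident to the centroid of $P_i$, or it has exactly one end in one of two given unions of consecutive branches at this centroid. In the second case it passes over one of four given positions of the contour, on its way from a corner to its successor. The edges passing over the position between $j$ and $j+1$ are sent from the descent from $j$. Those we are counting have labels in a window of width $\min(\rho_i,\ve\ell)$. By Lemma \ref{Lem_descent},
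\[
\cw(B)\le\Delta+\sum_{i\le C\ln n}\big(\Delta+C\ln n+C\min(\rho_i,\ve\ell)\big).
\]
We conclude with $\min(\rho_i,\ve\ell)\le\sqrt{\rho_i\ve\ell}$.

(ii) We use two results of \cite{Leh}. By its Lemma 5, for each $a<3/2$, the $r$-hull of the root of the uniform infinite quadrangulation has more than $xr^4$ faces with probability at most $C_ax^{-a}$. By its Lemma 9, a given hull with at most $n/2$ faces is at most $C$ times more likely in $Q_n$ than in the infinite map. So the root vertex $o$ of $Q_n$ satisfies
\begin{equation}\label{Eq_tail}
\P(h(o,r)>xr^4)\le Cx^{-1.45}\qquad(r\ge1,\ x>0).
\end{equation}
Thus $\E[h(o,4r)^{5/4}]\le Cr^5$. Since $o$ is a degree-biased vertex, (ii) follows from Markov's inequality.

(iii) We follow the covering argument of \cite[Section 5]{Leh}, keeping track of constants. On $\{H_n'\le K\}$, \eqref{Eq_dist} and \eqref{Eq_holder} show that $C_K(\ell/r)^{4.1}$ evenly spaced corners form an $r$-dense set. By re-rooting, each of their vertices satisfies \eqref{Eq_tail}, up to a factor $2$. The probability that one of them has $h(z,5r)>Hn(r/\ell)^{1.1}$ is at most
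\[
C_K(\ell/r)^{4.1}\big(H(\ell/r)^{2.9}\big)^{-1.45}\le C_KH^{-1.45}(r/\ell)^{0.1}.
\]
The sum over $r$ is small when $H$ is large.

(iv) Consider the subtree above a vertex $a$. The edges incident to its vertices with label larger than that of $a$ are determined by this subtree. Hence $m_R(v)$ is determined by the subtree above $a(v)$, the closest ancestor of $v$ whose label is smaller by $R+1$, if there is one. Say that $v$ is $K$-determined if $a(v)$ exists and its subtree has at most $K$ edges.

The occurrence of a given subtree is a finite pattern in the independent steps of the contour of a sequence of free trees. By Hoeffding's inequality, its counts in all intervals of $[0,2n]$ are within $n^{2/3}$ of their means, except with negligible probability. This survives the conditioning on the size. The frequency per vertex of a given subtree is its probability as a free tree.

By the many-to-one formula, the frequency of $K$-determined vertices increases, as $K\to\infty$, to the probability that a walk with uniform steps in $\{-1,0,1\}$ hits $-R-1$. This probability is $1$. So there is a constant $m_R$ such that the sum of $m_R(v)-m_R$ over the vertices first visited in any interval of the contour is $o(n)$, uniformly, in probability. By \eqref{Eq_dist} and \eqref{Eq_holder}, $\varphi$ oscillates by at most $CH_n'\vd^\alpha+o(1)$ on an interval of length $\vd n$. This gives (iv).
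\end{proof}

\section{Existence of the surface tension}\label{Sec_tension}

\subsection{Preliminaries}

The ratio $g_G$ is the two-point function of a ferromagnetic Ising model on $G$. By the Griffiths inequalities \cite{FV}, it is at most $1$, increases with $G$, and satisfies $g_G(x,z)\ge g_G(x,y)g_G(y,z)$. These facts hold for any edge weights in $[0,1]$. For infinite graphs we define $g_G$ by monotone limits. A set counted by $Z_{xy}$ is the union of a self-avoiding path and an even set. Hence
\begin{equation}\label{Eq_fisher}
q^{d^\dagger(x,y)}\le g_G(x,y)\le C(3q)^{d^\dagger(x,y)},
\end{equation}
with distances measured in $G$.

We also use the Simon--Lieb inequality \cite{Lieb}. Let $G'$ be a subgraph of $G$ containing $x$, and let $b$ range over the vertices of $G'$ incident to an edge of $G\setminus G'$. Then
\begin{equation}\label{Eq_lieb}
g_G(x,y)\le g_{G'}(x,y)+\sum_bg_{G'}(x,b)\,g_G(b,y),
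\end{equation}
where the first term is $0$ if $y\notin G'$.

The \emph{level} of a vertex of the tree is minus the smallest label among itself and its ancestors. The level of an edge of $Q_n^\dagger$ is that of the vertex it is sent from. For $j\ge1$, let $X_j$ be the set of vertices of level $j$ whose parent has level $j-1$. They have label $-j$. The edges joining them to their parents are the \emph{$j$-stems}, which we view as vertices of $Q_n^\dagger$. Let $G_{j,k}$ be the graph formed by the edges with level in $[j,j+k)$.

Both $f_i$ and $f_{p(i)}$ have an endpoint with the same level as $v_i$. This is clear if $p(i)=i-1$. Otherwise $L_{p(i)}=L_i$ and the labels in between are larger, so $v_{p(i)}$ and $v_i$ have the same level. By \eqref{Eq_dual}:
\begin{equation}\label{Eq_stems}
\text{An edge of level $<j$ and an edge of level $\ge j$ can only meet at a $j$-stem.}
\end{equation}

The corners of level at least $j$ are those of the subtrees above $X_j$, and all other corners have label larger than $-j$. So the edges of level at least $j$ are obtained by applying \eqref{Eq_dual} to the cyclic concatenation of the contours of these subtrees. The step following the last corner of a subtree is its stem. The graph $G_{j,k}$ depends only on these subtrees stopped at $X_{j+k}$.

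By the descent from a stem, we mean the descent from that last corner. Along it, the level is minus the label. It reaches a $(j+k)$-stem when it first meets the label $-j-k$.

In a free tree, given the tree stopped at $X_j$, the subtrees above $X_j$ are independent free trees, with shifted labels. We have
\begin{equation}\label{Eq_exit}
\E|X_j|=1,\qquad\P(X_j\ne\emptyset)=\frac2{(j+1)(j+2)} .
\end{equation}
The first identity is the many-to-one formula, and the second comes from the two-point function of \cite{BDG}.

\subsection{Subadditivity in the half-plane}

Apply the same construction to a sequence of independent free trees indexed by $\Z$, each followed by a $0$-stem. Let $s_0$ be the stem of tree $0$, and
\[
T_k=\min_{b\text{ a $k$-stem}}\ -\ln g_{G_{0,k}}(s_0,b).
\]
By \eqref{Eq_fisher} and \eqref{Eq_stems}, the minimum is attained and $T_k\ge(2\beta-\ln3)k-C$. Following the descent gives $T_k\le2\beta N_k$, where its length $N_k$ is dominated by a sum of $k$ geometric variables of mean $6$.

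The leftmost minimizer for $T_j$ depends only on the forest stopped at $X_j$. Seen from it, the subtrees above $X_j$ form an independent copy of the forest. So $T_{j+k}\le T_j+T_k'$, where $T_k'$ is a copy of $T_k$ independent of the stopped forest. Hence
\[
\tau=\lim_k\E[T_k]/k=\inf_k\E[T_k]/k\ \in[2\beta-\ln3,12\beta]
\]
exists. Iterating the inequality and using the law of large numbers, $(T_k/k-\tau)^+\to0$ in $L^1$. As $\E[T_k]\ge\tau k$, we get
\begin{equation}\label{Eq_lln}
T_k/k\to\tau\quad\text{in probability.}
\end{equation}

\subsection{Back to finite quadrangulations}

Let $-j_*$ be the smallest label, and let $f_*=f_i$ for a corner $i$ with this label. The face $f_*$ is incident to $v_*$, and $d(v_0,v_*)=j_*+1$.

\begin{lemma}\label{Lem_upper}
For every $\ve>0$, with probability tending to $1$, we have $-\ln g(f_0,f_*)\le(\tau+3\ve)j_*+\ln^5n$.
\end{lemma}

\begin{proof}
Fix $k$ with $\E[T_k]<(\tau+\ve)k$. In the half-plane, let $T_k^K$ be the analog of $T_k$ in which we keep only the edges sent from corners $i$ such that $i$ and $p(i)$ are in the trees $-K,\dots,K$. It decreases to $T_k$ as $K\to\infty$.

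In a free tree, we move from a $j$-stem to a $(j+k)$-stem, for $j=k,2k,\dots$, as long as $X_{j+k}\ne\emptyset$. Call the move \emph{wide} if $|X_j|>2K$. In that case, consider the $2K+1$ subtrees centered at the current one. If the descent reaches level $j+k$ within them, we move to a minimizer for $T_k^K$, at cost $T_k^K$. In all other cases we follow the descent, at cost $2\beta$ times its length. We set the cost to $0$ if $X_{j+k}=\emptyset$.

Each cost bounds $-\ln g$ between the two stems. Given the past, it is dominated by $2\beta$ times a sum of $k$ geometric variables. For $K$ large, the conditional mean cost of a wide move is therefore at most $(\tau+2\ve)k$. By Chernoff's bound, except with negligible probability, the total cost of the wide moves is at most $(\tau+3\ve)j_*+\ln^2n$.

When $|X_j|\le2K$, all subtrees above $X_j$ are trivial with probability at least $2^{-2K}$. So, except with negligible probability, there are at most $\ln^2n$ other moves, each of cost at most $\ln^2n$. These bounds survive the conditioning on the size. Finally, by Lemma \ref{Lem_descent} and the bound on $\Delta$, it costs $O(\ln^2n)$ to go from $f_0$ to the first stem along the descent, and from the last stem to $f_*$.
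\end{proof}

\begin{lemma}\label{Lem_lower}
For every $\ve>0$, with probability tending to $1$, we have $-\ln g(f_0,f_*)\ge\tau j_*-\ve\ell$.
\end{lemma}

\begin{proof}
Let $k=\lfloor\gamma\ell\rfloor$, with $\gamma>0$ small, to be chosen. Consider the multiples $j$ of $k$ with $\ve\ell\le j\le j_*-k-\ve\ell$. We work on $\{H_n'\le K\}$ with $K$ large, so that their number is bounded. Let $g_j$ be the maximum of $g_{G_{j,k}}(a,b)$ over $j$-stems $a$ and $(j+k)$-stems $b$. Let $g_{<j}$ be the maximum of $g_{G_{0,j}}(f_0,a)$ over $j$-stems $a$.

Use \eqref{Eq_stems} and apply \eqref{Eq_lieb} twice in $G_{0,j+k}$, first from $b$ with $G'=G_{j,k}$ and then from $f_0$ with $G'=G_{0,j}$. This gives $g_{<j+k}\le Cn^2g_jg_{<j}$. Likewise $g(f_0,f_*)\le Cn\,g_{<j+k}$. It thus suffices to show that, with probability as close to $1$ as we like, all these $j$ satisfy
\begin{equation}\label{Eq_strip}
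-\ln g_j\ge(\tau-C\ve)k,
\end{equation}
with $C$ depending only on $\beta$. The lemma then follows by changing $\ve$.

\emph{Absolute continuity.} By \eqref{Eq_holder}, the subtrees above $X_{j+k}$ have at least $\vd n$ edges in total, with $\vd=\vd(\ve,K)>0$. A forest of $N$ free trees has $e\ge1$ edges with probability $\frac N{2e+N}\binom{2e+N}{e}2^{-2e-N}\le C/e$, for every $N$. Let $F$ be an event depending on the tree stopped at $X_{j+k}$, on which $X_j\ne\emptyset$ and this stopped tree has at most $(1-\vd)n$ edges. By \eqref{Eq_exit},
\[
\P_{\rm free}(F\mid n\text{ edges})\le C\vd^{-1}\sqrt n\ \P_{\rm free}(F)\le C\vd^{-1}\ve^{-2}\ \P_{\rm free}(F\mid X_j\ne\emptyset).
\]
To show that such an event is unlikely, we may therefore use a free tree conditioned on $X_j\ne\emptyset$. In particular, by \eqref{Eq_exit}, we may assume $|X_j|\le K'\ell^2$ with $K'$ large.

\emph{Finitely many starting points.} Divide the subtrees above $X_j$ into a bounded number of groups of at most $\zeta\ell^2$ consecutive ones. Mark the last stem of each group. Call a subtree deep if it reaches the label $-j-\lfloor\ve k\rfloor$, which has probability at most $C(\ve k)^{-2}$. If $\zeta$ is small given the other parameters, it is unlikely that some group contains two deep subtrees.

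When no group does, each $j$-stem is separated from some marked stem by subtrees that are not deep. Their descents meet before level $j+\ve k$. By Lemma \ref{Lem_descent}, each $j$-stem is then within distance $C\ve k$ of a marked one in $G_{j,k}$. So we need only prove \eqref{Eq_strip} for marked $a$.

\emph{Cutting the strip open.} Given a marked stem $a'$, cut the cyclic contour just after $a'$. Remove from $G_{j,k}$ the edges whose corners $i$ and $p(i)$ are separated by the cut, and call the result $G^{a'}$. Given $|X_j|$, it can be coupled as a subgraph of the strip $G_{0,k}$ of the half-plane, with $a$ in the role of $s_0$. By \eqref{Eq_lln}, with high probability,
\[
g_{G^{a'}}(a,b)\le e^{-(\tau-\ve)k}\quad\text{for all marked $a,a'$ and all $(j+k)$-stems $b$.}
\]
The removed edges are sent from the first corner after the cut and from its iterated successors. So they lie within $d$-distance $k+C$ of $a'$. By \eqref{Eq_lieb} and \eqref{Eq_fisher}, if $d(a,a')\ge C_1k$ for a suitable $C_1=C_1(\beta)$, then $g_{G_{j,k}}(a,b)\le g_{G^{a'}}(a,b)+e^{-\tau k}$.

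It remains to find such an $a'$. By \eqref{Eq_stems}, the $j$-stems separate $f_0$ from $f_*$. Comparing labels shows that they are at distance at least $\ve\ell-C$ from both. By \eqref{Eq_conn}, with probability close to $1$, they form a set of diameter at least $\vd'\ell$, where $\vd'>0$ does not depend on $\gamma$. The marked stems are $Ck$-dense in this set. So $a'$ exists if $\gamma$ was chosen small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_tension}]
By the two lemmas, $|-\ln g-\tau d|/\ell\to0$ in probability when evaluated at faces incident to a uniform edge and to an independent uniform vertex. The choice of these faces changes it by $O(\Delta/\ell)$. Divide the contour into intervals of length about $\vd n$. Each interval sends a fraction at least $c\vd$ of the edges and visits a fraction at least $c\vd$ of the vertices. So with high probability, each pair of intervals contains a pair of faces at which the function is small. On a pair of intervals, the function oscillates by at most $CH_n'\vd^\alpha+o(1)$, by \eqref{Eq_dist}, \eqref{Eq_holder}, \eqref{Eq_dualdist} and \eqref{Eq_fisher}. We let $\vd\to0$.
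\end{proof}

\section{Proof of the bounds on the cost of interfaces}\label{Sec_inter}

We return to the deterministic setting of Section \ref{Sec_mix}. By Theorem \ref{Th_tension} and \eqref{Eq_fisher}, uniformly in $x$ and $y$,
\begin{equation}\label{Eq_g}
g(x,y)=e^{-(\tau D(\pi x,\pi y)+o(1))\ell},\qquad d^\dagger(x,y)\le Cd(x,y)+o(\ell).
\end{equation}

\subsection{From sets of vertices to regions}

A \emph{cycle} of $S$ is a finite sum modulo $2$ of arcs, in which every point is an endpoint an even number of times. The winding number modulo $2$ divides the complement of the arcs into two \emph{sides}, one of which may be empty. The sum $\oplus$ of sides of two cycles is a side of their sum. A region is a side of its boundary. Equalities between sides are understood up to finite unions of arcs, which are nowhere dense. If a cycle $z$ has small diameter $\ve$, exactly one of its sides has diameter at most $\omega(\ve)$, because $S$ is homeomorphic to the sphere. We denote this side by $I(z)$.

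For a set $z$ of edges of $Q_n^\dagger$, let $\pi(z)$ be the sum of the geodesics $[\pi x,\pi y]$ over its edges $xy$. For $U\subset V$, define
\[
\Pi(U)=\bigoplus_{v\in U}I\big(\pi(\partial\{v\})\big).
\]
The map $\Pi$ is additive, $\Pi(U)$ is a side of $\pi(\partial U)$, and it lies within distance $o(1)$ of $\pi(U)$. In particular $\Pi(I(z))=I(\pi(z))$ when the even set $z$ has small diameter. The next lemma says that $\Pi$ has odd degree.

\begin{lemma}\label{Lem_degree}
Let $\ve$ be small. Let $\Gamma$ be a finite graph embedded in $S$, possibly with edges of infinite length. Let $F_1,\dots,F_k$ be unions of faces, of diameter at most $\ve$, such that $\bigoplus_iF_i=S$. For each vertex $a$ of $\Gamma$, let $x_a$ be a face of $Q_n$ with $\pi x_a\to a$. For each edge $e=ab$, let $\xi_e$ be a set of edges of $Q_n^\dagger$ with odd vertices $\{x_a\}\oplus\{x_b\}$, such that $e\cup\pi(\xi_e)$ has diameter at most $\ve$. Then the sets $U_i=I(\bigoplus_{e\in\partial F_i}\xi_e)$ satisfy $\bigoplus_iU_i=V$. Moreover $\Pi(V)=S$.
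\end{lemma}

\begin{proof}
Fix a geodesic $[a,\pi x_a]$ for each $a$, and let $C_e=I(e+\pi(\xi_e)+[a,\pi x_a]+[b,\pi x_b])$. Both $\Pi(U_i)$ and $F_i\oplus\bigoplus_{e\in\partial F_i}C_e$ are sides of $\pi(\partial U_i)$ of small diameter, so they are equal. Each $e$ belongs to an even number of the $\partial F_i$. Summing over $i$ gives $\Pi(\bigoplus_iU_i)=S$. For the same reason $\bigoplus_iU_i$ has empty boundary. It is not empty, so it is $V$.
\end{proof}

Such data always exist: take a fine topological triangulation of $S$, and geodesics of $Q_n^\dagger$ for the $\xi_e$. So $\Pi(V\setminus U)$ is always the complement of $\Pi(U)$. For fixed $\rho>0$, it follows that:
\begin{equation}\label{Eq_agree}
\parbox{0.85\textwidth}{If $v$ is at distance at least $2\rho\ell$ from $\partial U$, the ball of radius $\rho$ around $\pi v$ is inside $\Pi(U)$ if $v\in U$, and outside $\Pi(U)$ otherwise.}
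\end{equation}

\subsection{Coarse graining}

A \emph{marking} $\mk$ of $\vs$ is a set of vertices on its loops. It cuts the loops into \emph{segments}, an unmarked loop being one segment without endpoints. Let $\Phi_K(\vs)$ be the maximum, over the markings with at most $K$ marks, of $\sum D(\pi x,\pi y)$. The sum is over the segments with endpoints $x,y$. The following bound is a version of the skeleton estimate of \cite{PV}.

\begin{lemma}\label{Lem_skeleton}
For fixed $K$ and $w$, we have $\mu(\Phi_K\ge w)\le e^{-(\tau w-o(1))\ell}$.
\end{lemma}

\begin{proof}
There are polynomially many choices for the marks $x_1,\dots,x_k$ and for the mark $x_i'$ that follows $x_i$ on its loop. Fix one choice. Let $\gamma_i$ be the part of the loop from $x_i$ to the vertex $y_i$ just before $x_i'$. These paths are vertex-disjoint and cover the marked loops.

Let $G_i$ be the split dual graph with the vertices of $\gamma_1,\dots,\gamma_{i-1}$ removed. As this graph has degree at most $3$, given marked loops are present with probability at most
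\[
\prod_iq^{|\gamma_i|}\,Z(G_{i+1})/Z(G_i).
\]
The union of $\gamma_i$ and an even set of $G_{i+1}$ is counted by $Z_{x_iy_i}(G_i)$. So the sum of the $i$-th factor over the paths from $x_i$ to $y_i$ is at most $g_{G_i}(x_i,y_i)\le g(x_i,x_i')/q$. There are three choices for the edge from $y_i$ to $x_i'$. Summing successively over $i=k,\dots,1$ gives at most $(3/q)^k\prod_ig(x_i,x_i')$, and we conclude with \eqref{Eq_g}.
\end{proof}

Let $r=\lfloor\ve\ell\rfloor$ be the threshold for long loops. Call a marking \emph{fine} if all segments have length at most $r$. For a segment $s$ with endpoints $x,y$, let $z_s=\pi(s)+[\pi x,\pi y]$. For an unmarked loop, let $z_s=\pi(s)$. To a fine marking we associate
\begin{equation}\label{Eq_region}
A(\vs,\mk)=\Pi(U_\vs)\oplus\bigoplus_sI(z_s).
\end{equation}
This is a side of the cycle $\sum[\pi x,\pi y]$.

By uniqueness, two geodesics between points of the image of $\pi$ have a connected intersection. The union of all these geodesics is thus a finite graph. Each $A(\vs,\mk)$ is a region of this graph, and $\Per(A(\vs,\mk))\le\Phi_K(\vs)$ if $|\mk|\le K$. Moreover $A(\vs,\emptyset)$ is empty on $\Omega^+$, and equal to $S$ on $\Omega^-$.

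\begin{proof}[Proof of Proposition \ref{Prop_barrier}]
Let $C_0=\tau w/\kappa$ and $K=\lceil3C_0/\ve\rceil$, and define
\[
\GG=\{\Lambda\le C_0\ell,\ \Phi_{3K}\le w\}.
\]
The bound on $\mu(\GG^c)$ follows from \eqref{Eq_long} and Lemma \ref{Lem_skeleton}. For $\vs\in\GG$, any marking can be made fine by adding at most $K$ marks on its segments longer than $r$. Let $\mk(\vs)$ be obtained in this way from the empty marking.

Let $\vs,\vs'\in\GG$ differ at one vertex $v$. Delete the marks of $\mk(\vs)$ that lie on faces incident to $v$. The remaining marks are on loops of $\vs'$. Complete them to a fine marking $\mk'$ of $\vs'$, with $|\mk'|\le2K$.

The segments of $(\vs,\mk(\vs))$ that avoid the faces incident to $v$ are also segments of $(\vs',\mk')$. The other ones lie within distance $Cr$ of $v$. So do the new segments, which use only edges of those and edges incident to $v$. By \eqref{Eq_region}, the regions $A(\vs,\mk(\vs))$ and $A(\vs',\mk')$ differ by a set of diameter at most $\omega(\ve)$.

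Next, add the marks of $\mk(\vs')$ one by one, and then delete the other marks one by one. All intermediate markings are fine and have at most $3K$ marks. Each step changes the region by a set of diameter at most $\omega(\ve)$.

A path within $\GG$ from $\Omega^+$ to $\Omega^-$ would therefore give an $\omega(\ve)$-sweepout with all perimeters at most $w$. For $\ve$ small this contradicts $w<W$.
\end{proof}

\subsection{Inserting an interface}

We now force an interface along given curves, at the optimal cost. We use the same randomness for all curves in a graph, so that a local change of the curve produces a local change of the spins.

\begin{lemma}\label{Lem_insert}
Let $\Gamma$ be a finite graph embedded in $S$, whose edges have finite length and distinct endpoints. Let $\vd>0$, and choose faces $x_a$ as in Lemma \ref{Lem_degree}. Let $\eta=\partial U_\vs$, with $\vs$ of law $\mu$. There are random edge sets $\xi_e$, and an event $\HH$ of probability $1-o(1)$, with the following properties. On $\HH$, for each edge $e=ab$, the odd vertices of $\xi_e$ are $x_a$ and $x_b$, and $\pi(\xi_e)$ is within distance $\vd$ of $e$. For every region $A$ of $\Gamma$ and every even set $\eta'$,
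\[
\P\Big(\eta\oplus\bigoplus_{e\in\partial A}\xi_e=\eta',\ \HH\Big)\le e^{(\tau\Per(A)+\vd)\ell}\,\P(\eta=\eta').
\]
\end{lemma}

\begin{proof}
Remove an arc of small length $\rho$ at both ends of each edge $e$. The remaining closed arcs $e^\circ$ are at mutual distance at least $10\rho'$, for some $0<\rho'<\rho$. Choose faces $y_e,y_e'$ whose images tend to the endpoints of $e^\circ$. By \eqref{Eq_g}, we can join them to $x_a$ and $x_b$ by dual paths of length at most $C\rho\ell$. Let $K_e$ be the sum modulo $2$ of these two paths.

Let $N_e'\subset N_e$ be the subgraphs of $Q_n^\dagger$ induced by the faces whose image is within $2\rho'$, respectively $3\rho'$, of $e^\circ$. Cut $e^\circ$ into finitely many pieces of length at most $\rho'$, and approximate their endpoints by faces. For two consecutive faces, \eqref{Eq_lieb} and \eqref{Eq_g} show that $g_{N_e'}\ge g/2$. Multiplying these bounds,
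\begin{equation}\label{Eq_tube}
g_{N_e'}(y_e,y_e')\ge e^{-(\tau\,\mathrm{length}(e)+o(1))\ell}.
\end{equation}

Let $O_e$ be the subgraph induced by the vertices of $N_e$ that are not connected in $\eta$ to the complement of $N_e$. Let $\HH$ be the event that $N_e'\subset O_e$ for all $e$. A component of $\eta$ is a closed trail. So the probability that some component has $k$ edges is at most $Cn(3q)^k$, and $\P(\HH)\to1$.

Given $\eta\in\HH$, sample independent edge sets $\zeta_e\subset O_e$ with odd vertices $y_e,y_e'$, with probability $q^{|\zeta_e|}/Z_{y_ey_e'}(O_e)$. Set
\[
\xi_e=(\eta\cap O_e)\oplus\zeta_e\oplus K_e .
\]
Let $\eta''=\eta'\oplus\bigoplus_{e\in\partial A}K_e$. The event in the statement says that $\eta''$ is obtained from $\eta$ by replacing $\eta\cap O_e$ with $\zeta_e$ for each $e\in\partial A$.

No edge of $\eta$ leaves $O_e$. So the graphs $O_e$ can be recovered from $\eta''$ by the rule that defined them. Hence $\eta''$ determines the $\zeta_e$ for $e\in\partial A$, and it determines $\eta$ up to the choice of an even set in each of these $O_e$. Summing over these even sets, the probability is at most
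\[
\frac{q^{|\eta''|}}{Z(Q_n^\dagger)}\prod_{e\in\partial A}\frac{Z(O_e)}{Z_{y_ey_e'}(O_e)}
\le\P(\eta=\eta')\prod_{e\in\partial A}\frac{q^{-|K_e|}}{g_{N_e'}(y_e,y_e')} .
\]
We conclude with \eqref{Eq_tube}, taking $\rho$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_sweep}]
Take a $\vd$-sweepout $A_0,\dots,A_k$ with perimeters at most $W+\vd$. Subdivide the edges of its graph so that they have distinct endpoints and diameter at most $\vd$, and apply Lemma \ref{Lem_insert}. Let $\vs^0$ be one of the two configurations with $\partial U_{\vs^0}=\eta$, chosen in $\Omega^+$ when possible. This gives (i).

On $\HH$, define $U_i$ as in Lemma \ref{Lem_degree} with $F_i=A_{i-1}\oplus A_i$. Obtain $\vs^i$ from $\vs^{i-1}$ by flipping the spins of $U_i$. This set lies in a deterministic ball of radius $\omega(\vd)\ell$, and $\vs^k=-\vs^0$ by Lemma \ref{Lem_degree}. This gives (ii) for $\vd$ small. Finally $\partial U_{\vs^i}=\eta\oplus\bigoplus_{e\in\partial A_i}\xi_e$, so (iii) follows from Lemma \ref{Lem_insert}.
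\end{proof}

\section{Proof of the phase coexistence theorem}\label{Sec_wulff}

We first draw the consequences of the bounds on hulls. Let $r\le c\ell$, with $c$ small. By \eqref{Eq_conn}, all faces far from $v$ lie in one component of the complement of the faces incident to $B(v,r-1)$. The other faces have their vertices in a ball of small volume. By Euler's formula there are fewer than $n/2$ of them. So the $r$-hull is the complement of this component, and $h(v,r)$ is its true size.

If a loop $c$ visits only faces incident to $B(v,r-1)$, the vertices of the far component all lie on its large side. So $|I(c)|\le4h(v,r)$. Also $|B(v,r)|\le4h(v,r)$. Decreasing $\ve_0$ if needed, Proposition \ref{Prop_geo}(ii) and (iii) give, for loops of length at most $\ve_0\ell$,
\begin{equation}\label{Eq_iso}
|I(c)|\le Cn(|c|/\ell)^{1.1},\qquad
\sum_{c:\,|I(c)|>K}(qe^\kappa)^{|c|}\,|I(c)|\le CnK^{-1/4}.
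\end{equation}
In the same way, for $r\ge1$, $Y\subset V$ and fixed $R$,
\begin{equation}\label{Eq_balls}
|B(v,r)|\le Cn(r/\ell)^{1.1},\qquad
\sum_{y\in Y}|B(y,R)|\le C_R\,n\,(|Y|/n)^{1/5},
\end{equation}
the second by H\"older's inequality. By the first bound, arcs of finite length in $S$ have zero volume. It also has the following consequence.
\begin{equation}\label{Eq_nbhd}
\parbox{0.85\textwidth}{If the threshold for long loops is $\ve\ell$, if $\Lambda\le C_0\ell$ and if $\rho\le\ve$, at most $CC_0\rho^{0.1}n$ vertices are within distance $\rho\ell$ of a long loop.}
\end{equation}

Let $m_*=\lim_{R\to\infty}m_R$. Let $N_K$ be the sum of $|I(c)|$ over the short loops of $\vs$ with $|I(c)|>K$.

\begin{lemma}\label{Lem_pos}
We have $m_*>0$.
\end{lemma}

\begin{proof}
Let $F_v=\vs_v\prod(-1)$, the product being over the short loops with $v\in I(c)$ and $|I(c)|\le K$. Such a set $I(c)$ is connected by steps of length at most $2$. So $F_v$ is an odd function of the spins in $B(v,2K+2)$. On $\Omega^+$ we have $F_v=1$ for all but $N_K$ vertices. By \eqref{Eq_iso}, we can fix $K$ such that $\sum_v\mu^+(F_v)\ge n/2$.

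Condition on the spins outside $B(v,2K+2+R)$. This boundary condition and its opposite both lie between minus and plus. By the monotone coupling, the conditional mean of $F_v$ is at most $\sum_{u\in B(v,2K+2)}m_R(u)$. By \eqref{Eq_local}, the same bound holds for $\mu^+(F_v)$, up to a negligible error. Thus
\[
n/3\le\sum_um_R(u)\,|B(u,2K+2)|
\]
for each fixed $R$. If $m_R\to0$, this contradicts \eqref{Eq_balls} and Proposition \ref{Prop_geo}(iv).
\end{proof}

Define the \emph{phase} $\chi$ by erasing the short loops:
\[
U_\chi=U_\vs\oplus\bigoplus_{c\text{ short}}I(c).
\]
The loops of $\chi$ are the long loops of $\vs$. The next lemma shows that, at the scale $e^{-\ell}$, the magnetization is a function of the phase.

\begin{lemma}\label{Lem_bulk}
For all $\vd>0$ and $L<\infty$, there is $\ve>0$ such that, with threshold $\ve\ell$, for every Borel set $\Theta\subset S$ whose topological boundary has zero volume,
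\[
\mu\Big(\Big|\sum_{v:\,\pi v\in\Theta}(\vs_v-m_*\chi_v)\Big|>\vd n\Big)\le e^{-L\ell}.
\]
\end{lemma}

\begin{proof}
Let $\vd'>0$ be small and $s=2(L+1)\ell/(\vd'n)$. By the first bound in \eqref{Eq_iso}, if $\ve$ is small, every short loop satisfies $s|I(c)|\le\kappa|c|$. This is where the exponent $1.1>1$ is needed. By \eqref{Eq_peierls} and the second bound in \eqref{Eq_iso}, we get $\mu(e^{sN_K})\le\exp(CsnK^{-1/4})$. For $K$ large, it follows that $\mu(N_K>\vd'n)\le e^{-(L+1)\ell}$. So we may assume $N_K\le\vd'n$. By \eqref{Eq_long}, we may also assume $\Lambda\le(L+1)\ell/\kappa$.

Partition $\Theta$ into finitely many sets of diameter at most $\rho$ whose boundaries have zero volume. Call their preimages in $V$ \emph{cells}. A cell is \emph{pure} if $\chi$ is constant on the cell and its neighbors. By \eqref{Eq_nbhd}, for $\rho$ small, the cells that are not pure contain at most $\vd'n$ vertices.

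Fix $R$ with $m_R\le m_*+\vd'$. By the planar separator theorem \cite{LT}, we can remove a set $Y$ containing an arbitrarily small fraction of $V$, so that all remaining components have size at most a constant $K'$. By \eqref{Eq_balls}, we can ensure that the set $Y'$ of vertices within distance $R+K+1$ of $Y$ has $|Y'|\le\vd'n$.

Given the spins of $Y$, the components are independent, and the mean of $\vs_v$ is at most $m_R(v)$ for $v\notin Y'$. Use Hoeffding's inequality and Proposition \ref{Prop_geo}(iv). For any fixed $\vd''>0$, except with probability $e^{-cn}$, every cell $P$ satisfies
\[
\sum_{v\in P}\vs_v\le(m_*+\vd')|P|+2|P\cap Y'|+\vd''n .
\]
For the other direction, reveal the set $Y''$ made of $Y$, the minus clusters meeting $Y$, and the neighbors of these clusters. The remaining components are independent, have size at most $K'$, and have plus boundary conditions. There the mean of $\vs_v$ is at least $m_{K'}(v)$, and $m_{K'}\ge m_*$. So, except with probability $e^{-cn}$, every cell satisfies
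\[
\sum_{v\in P}\vs_v\ge m_*|P|-2|P\cap Y''|-\vd''n .
\]

A vertex of $Y''\setminus Y'$ belongs to, or is adjacent to, a minus cluster with more than $K$ vertices. A minus vertex with $\chi=1$ lies in $I(c)$ for some short loop, and so does its cluster. Hence at most $N_K$ vertices with $\chi=1$ lie in such clusters. By \eqref{Eq_balls}, the pure cells with $\chi=1$ contain at most $C\vd'^{1/5}n$ vertices of $Y''$.

The pure cells with $\chi=-1$ are handled by symmetry. We sum over the cells, taking $\vd'$ and then $\vd''$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_wulff}]
Along an $\ve$-sweepout, the volume changes by steps of size $\omega(\ve)$. So $J(u)\le W<\infty$ for $u<1/2$. When $\Lambda=0$ the phase is constant. By \eqref{Eq_long} and Lemma \ref{Lem_bulk}, for each $\vd>0$ there is $c>0$ such that
\begin{equation}\label{Eq_conc}
\mu\big(\big||M|-m_*\big|>\vd\big)\le e^{-c\ell}.
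\end{equation}

\emph{Upper bound on $\mu(|M|\le m)$.} Apply Lemma \ref{Lem_bulk} with $\Theta=S$ and $L=\tau W+1$. Except with probability $3e^{-L\ell}$, its conclusion holds and $\Lambda\le L\ell/\kappa$. If moreover $|M|\le m$, then $|U_\chi|/n\in[u-C\vd,1-u+C\vd]$.

Mark the long loops so that their segments have length at most $\rho\ell$, with $\rho$ small. This uses a bounded number $K$ of marks. By \eqref{Eq_region}, the region $A=A(\vs,\mk)$ agrees with $\Pi(U_\chi)$ at distance more than $\omega(\rho)$ from the image of the long loops. Partition $S$ into small cells as in the previous proof. By \eqref{Eq_agree} and \eqref{Eq_nbhd}, we get $|\vol(A)-|U_\chi|/n|\le\vd$ for $\rho$ small. Therefore $\Phi_K(\vs)\ge\Per(A)\ge J(u-C\vd)$. By Lemma \ref{Lem_skeleton}, letting $\vd\to0$,
\[
\liminf-\ell^{-1}\ln\mu(|M|\le m)\ge\tau J(u-).
\]

\emph{Lower bound on $\mu(|M|\le m)$.} Choose a region $A$ with $u+\vd\le\vol(A)\le1-u-\vd$ and $\Per(A)\le J(u+\vd)+\vd$. Subdivide the edges of its graph to diameter at most $\rho$, with $\rho<\vd$, and apply Lemma \ref{Lem_insert} with parameter $\rho$.

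With the notation of Lemma \ref{Lem_degree}, one side $U$ of $\bigoplus_{e\in\partial A}\xi_e$ satisfies $\Pi(U)=A\oplus\bigoplus_{e\in\partial A}C_e$. By \eqref{Eq_agree}, $U$ agrees with $\pi^{-1}(A)$ at the vertices whose image is at distance more than $\omega(\rho)$ from the graph. The other vertices form a fraction at most $\omega(\rho)$ of $V$.

Let $\vs'$ be obtained from $\vs$ by flipping the spins of $U$. Apply Lemma \ref{Lem_bulk} to $A$ and to its complement. With probability tending to $1$,
\[
|M(\vs')|\le m_*|1-2\vol(A)|+\omega(\rho)\le m-2\vd m_*+\omega(\rho).
\]
This is at most $m$ for $\rho$ small. Since $|M(\vs')|$ depends only on $\partial U_{\vs'}$, Lemma \ref{Lem_insert} gives
\[
1-o(1)\le e^{(\tau\Per(A)+\vd)\ell}\,\mu(|M|\le m).
\]
Letting $\vd\to0$, we obtain $\limsup-\ell^{-1}\ln\mu(|M|\le m)\le\tau J(u+)$.

Finally, comparing this with \eqref{Eq_conc} shows that $J(u+)>0$ for every $u\in(0,1/2)$. As $J$ is nondecreasing, it is positive on $(0,1/2)$.
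\end{proof}

\end{document}
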